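\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,slashed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Lb}{\underline{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\mb}{\bar{\mathfrak{m}}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\scri}{\mathscr{I}^+}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\sA}{\slashed{A}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\jt}{\langle\tau\rangle}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ca}{\mathsf{a}}
\newcommand{\cb}{\mathsf{b}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\cd}{\mathsf{d}}
\newcommand{\ce}{\mathsf{e}}
\newcommand{\ck}{\mathsf{k}}
\newcommand{\cp}{\mathsf{p}}
\newcommand{\cq}{\mathsf{q}}
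\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Yang--Mills on Kerr]{Small Yang--Mills fields outside a subextremal Kerr black hole: energy bound and convergence to a Coulomb solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Yang--Mills equation, with an arbitrary compact gauge group, outside a Kerr black hole in the whole subextremal range $|a|<M$. For small initial data, without any symmetry assumption, we prove that the energy stays bounded, that a Morawetz estimate holds, and that the connection converges at a polynomial rate to a stationary Coulomb solution. The extreme components of the curvature satisfy exact gauge-covariant Teukolsky equations. We estimate these for every small connection, whether or not it decays in time. We then recover the charge and the connection from the equations induced on null infinity.
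\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Maxwell field outside a rotating black hole has bounded energy and settles down to a Coulomb solution. Andersson and Blue \cite{AB} proved this for very slow rotation, and it is now known for all $|a|<M$. Here we prove the corresponding nonlinear statement, for the Yang--Mills equation and for all $|a|<M$.

By scaling we take $M=1$. Let $\Delta=r^2-2r+a^2$, let $r_+$ be its larger root, and let $p=r-ia\cos\theta$. In ingoing coordinates $(v,r,\theta,\varphi)$ the Kerr metric is given by $|p|^2g^{-1}=-L\Lb+\mm\mb$, where the products are symmetric and
\[
L=\Delta\partial_r+2(r^2+a^2)\partial_v+2a\partial_\varphi,\qquad
\Lb=-\partial_r,\qquad
\mm=\partial_\theta+\frac{i}{\sin\theta}\partial_\varphi+ia\sin\theta\,\partial_v .
\]
Set $\tau=v-2r-4\log r$, $x=1/r$ and $x_+=1/r_+$. The metric $\hat g=|p|^{-2}g$ is smooth on
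\[
\Mb=\mathbb R_\tau\times[0,x_+]_x\times\mathbb S^2 .
\]
The boundary of $\Mb$ consists of future null infinity $\scri=\{x=0\}$ and the future event horizon $\{x=x_+\}$. The level sets $\Sigma_\tau$ of $\tau$ are compact and space-like for $\hat g$. We write $T=\partial_\tau$ for the stationary Killing field.

Let $G$ be a compact Lie group, and give its Lie algebra $\mathfrak g$ an invariant norm. A connection is a $\mathfrak g$-valued $1$-form $A$, with curvature $F=dA+\frac12[A\wedge A]$ and covariant derivative $D=d+\ad A$. The Yang--Mills equation
\begin{equation}\label{eq:YM}
d_A{*F}=0
\end{equation}
is the same for $g$ and $\hat g$. Initial data are the pull-backs $(\mathbf A,\mathbf E)$ of $(A,*F)$ to $\Sigma_0$, subject to the constraint $d_{\mathbf A}\mathbf E=0$. The curvature is determined by
\[
\alpha_+=F(L,\mm),\qquad \alpha_-=F(\Lb,\mb),\qquad \rho=\tfrac12\big(F(L,\Lb)+F(\mb,\mm)\big),
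\]
and we put $\Psi=(p/\bar p)\rho$. For large $r$, the components of $F$ in an orthonormal frame for $g$ have the sizes $|\alpha_-|/r$, $|\rho|/r^2$ and $|\alpha_+|/r^3$. With $dS$ the standard measure on $\mathbb S^2$, the energy is
\[
E[F](\tau)=\int_{\Sigma_\tau}\big(|\alpha_-|^2+|\rho|^2+x^2|\alpha_+|^2\big)\,dx\,dS .
\]
It is comparable to the flux generated by a stationary time-like vector field that equals $T$ for large $r$, so it does not degenerate at the horizon.

For $q\in\mathfrak g$, the Coulomb solution of charge $q$ is
\[
A_q=-q\Big(\frac{r}{|p|^2}(dv-a\sin^2\theta\,d\varphi)-\frac{2\,dr}{r}\Big).
\]
It is smooth on $\Mb$, and its curvature $F_q$ has $\alpha_\pm=0$ and $\Psi=q$. Forms are measured with a smooth $T$-invariant Riemannian metric on $\Mb$.

\begin{theorem}[Energy bound and convergence to a Coulomb solution]\label{thm:main}
Let $|a|<1$, let $G$ be compact, and let $0<\delta<1/2$ and $N\ge12$. There are constants $\epsilon_0,C>0$ with the following property. If $(\mathbf A,\mathbf E)$ are smooth data on $\Sigma_0$ with
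\[
\epsilon=\|(\mathbf A,\mathbf E)\|_{H^{N+6}(\Sigma_0)}\le\epsilon_0,
\]
then the solution of \eqref{eq:YM} is smooth on $\Mb\cap\{\tau\ge0\}$ and
\[
E[F](\tau)\le C\epsilon^2\qquad\text{for all }\tau\ge0 .
\]
Moreover, there is $q\in\mathfrak g$ with $|q|\le C\epsilon$ such that, after a gauge transformation of class $C^3$,
\begin{gather*}
E[F-F_q](\tau)\le C\epsilon^2\jt^{-2+2\delta},\qquad |A-A_q|+|\Psi-q|\le C\epsilon\jt^{-1+\delta},\\
|\alpha_-|\le C\epsilon\jt^{-2+\delta},\qquad |\alpha_+|\le C\epsilon\,r^{\delta}(1+\tau/r)^{-2}.
\end{gather*}
On each region $r\le R$ one also has $|\alpha_\pm|+|D\Psi|\le C_R\,\epsilon\jt^{-2}$.
\end{theorem}

In particular, the family of small Coulomb solutions is asymptotically stable. The data may be charged. The theorem also applies to small data on an asymptotically flat, horizon-crossing hypersurface which agree with Coulomb data outside a fixed bounded set. Indeed, by finite speed of propagation and Cauchy stability, these induce small smooth data on some $\Sigma_\tau$.

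Some smallness is necessary, since there are non-Coulomb static solutions already for $a=0$ \cite{BRZ,HH}. We do not claim that the rates or the number of derivatives are optimal, and the constants are not uniform as $|a|\to1$.

Theorem \ref{thm:main} rests on a space-time estimate. Let $\mathfrak D$ stand for any covariant derivative along $T$, along $r\partial_r$ at fixed $\tau$, or along a rotation of $\mathbb S^2$.

\begin{theorem}[Morawetz estimate]\label{thm:Mor}
Under the same hypotheses,
\[
\sum_{j\le N}\int_0^\infty\int_{\Sigma_\tau}\frac{|\mathfrak D^j\alpha_+|^2+|\mathfrak D^j\alpha_-|^2}{r^{1+2\delta}}\,dr\,dS\,d\tau\le C\epsilon^2 .
\]
\end{theorem}

There are four main difficulties.
\begin{enumerate}
\item The charge is not conserved, so the final Coulomb solution cannot be subtracted at the start. It also acts on the radiation, as a long-range first-order term that does not decay in time. We make no subtraction. We show that $\alpha_\pm$ satisfy homogeneous Teukolsky equations twisted by $A$, and we estimate these assuming only that $A$ is small.
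\item The orbiting null geodesics cost a derivative, so a small first-order term cannot be absorbed directly. We commute with an operator that vanishes on the null geodesics escaping from the orbiting ones. A further loss, in the regularity required of $A$, is avoided by commuting with $D_T$ instead of $T$.
\item Because of superradiance there is no positive conserved energy. We work at fixed frequency, use the behaviour of the null geodesics at high frequency, and use mode stability at bounded frequency.
\item The twisted equation is a perturbation of the untwisted one near $\scri$ only if $A(T)$ vanishes there. In that gauge, the connection on $\scri$ is the time integral of the radiation field, which the Morawetz estimate controls only in $L^2$. We show that the radiation field is a time derivative up to quadratic terms.
\end{enumerate}

\subsection{Previous results}
For the Maxwell equation, decay was proved in \cite{Bl} for $a=0$ and in \cite{AB,Ma} for $|a|\ll M$. In the full subextremal range, the scalar wave equation was treated in \cite{DRSR} and the Teukolsky equation in \cite{ST,Mi}. Benomio and Teixeira da Costa \cite{BT} then obtained boundedness and decay for all the Maxwell components. These results depend on the mode stability theorems of \cite{Wh,AMPW,TdC}.

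Yang--Mills fields remain regular on Minkowski space \cite{EM} and on every globally hyperbolic space-time of dimension four \cite{CS}. These theorems say nothing about late times outside a black hole. There, to our knowledge, the literature on the decay of non-abelian fields is confined to spherically symmetric fields on the Schwarzschild space-time. Ghanem and H\"afner \cite{GH} proved decay for small, purely magnetic $SU(2)$ fields in this class, which excludes the Coulomb solutions. Tails and large solutions in the same class are studied in \cite{BCR,BRZ,HH}.

Among other nonlinear problems, the Maxwell--Born--Infeld system for $a=0$ is treated in \cite{Pa}, and the abelian Maxwell--Higgs system for $|a|\ll M$ is studied in \cite{GMA}. Quasilinear wave equations for $|a|<M$ are treated in \cite{DHRT,Hi1}. The latter paper allows a stationary state, in a model whose nonlinearity vanishes on that state. The stability of the subextremal Kerr family under the vacuum equations is the subject of \cite{Hi2,Sz}.

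Several ideas below come from earlier work. The commutator in item (2) is modelled on that of Holzegel and Kauffman \cite{HK}, who treated the scalar wave equation with small stationary first-order terms. The same mechanism appears microlocally in \cite{Dy}. The estimates at the two boundaries are fixed-frequency forms of the red-shift and $r^p$ estimates \cite{DR1,DR2} and of radial point estimates \cite{Va}. That superradiant frequencies are not trapped is a central observation of \cite{DRSR}, and the behaviour of the Teukolsky operator at the trapped set was analysed in \cite{Mi}. The use of defect measures follows \cite{Bu}, and the function $\tau$ is as in \cite{PM}. Lemma \ref{lem:null} is Teukolsky's computation \cite{Te} carried out for a non-abelian connection; see \cite{Ar} for a related covariant formalism.

Apart from standard tools, the proof uses only the global regularity theorem of \cite{CS} and the two facts about the linear Teukolsky equation stated in Theorem \ref{thm:known}.

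\subsection{Outline of the proof and the core estimates}\label{ss:outline}
The norms $X^k_\delta$, which are $L^2$ in time, are defined in section \ref{s:geometry}. Let $u_\pm=(r/\bar p)\alpha_\pm$. On an interval $0\le\tau\le\tau_*$ with $\tau_*\ge2$, put
\[
\XX=\|u_+\|_{X^N_\delta}+\|u_-\|_{X^N_\delta}.
\]
Let $\NN$ be the norm \eqref{eq:N} of the connection on the same interval; it is a supremum in time. We prove that there is $\epsilon_1>0$ such that, if $\NN\le\epsilon_1$ and $\epsilon$ is small, then
\begin{align}
\XX&\le C\epsilon,\tag{I}\label{I}\\
\NN&\le C(\epsilon+\XX+\NN^2),\tag{II}\label{II}
\end{align}
with $C$ independent of $\tau_*$. The quantity $\NN$ is continuous in $\tau_*$ and is $O(\epsilon)$ for $\tau_*=2$. If $\epsilon_1$ and then $\epsilon_0$ are small, a continuity argument therefore gives
\begin{equation}\label{eq:global}
\XX+\NN\le C\epsilon\qquad\text{for }\tau_*=\infty .
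\end{equation}
This implies Theorem \ref{thm:Mor}, because the bound on $\NN$ allows ordinary derivatives to be replaced by covariant ones.

Estimate \eqref{I} follows from two estimates for the linear Teukolsky operators $\PP_s$, $s=\pm1$. Let $\mathscr C$ be the class of smooth $u$ of spin weight $s$ on $\Mb$ such that $u=0$ for $\tau\le0$ and $\PP_su=0$ for large $\tau$. Let $k\ge3$ and $0<\beta<2+s$. We show that each $u\in\mathscr C$ belongs to $X^k_\beta$, and that
\begin{align}
\|u\|_{X^k_\beta}&\le C\big(\|\PP_su\|_{X^{k-1}_\beta}+\|\partial_\tau^ku\|_{L^2(\{x\in I\})}\big),\tag{III}\label{III}\\
\|u\|_{X^k_\beta}&\le C\|(\PP_s+B)u\|_{X^k_\beta}.\tag{IV}\label{IV}
\end{align}
Here $I\subset(0,x_+)$ is a compact interval. In \eqref{IV}, $B$ is any first-order b-operator whose coefficients are sufficiently small in $C^k_b$ (see subsection \ref{ss:norms}). These coefficients may be matrices and may depend on $\tau$.

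Section \ref{s:geometry} derives the equations and fixes the gauge. Section \ref{s:charge} proves \eqref{II}. Section \ref{s:twisted} deduces \eqref{I} from \eqref{III} and \eqref{IV}, which are proved in section \ref{s:Fourier}. Section \ref{s:decay} deduces Theorem \ref{thm:main} from \eqref{eq:global} and \eqref{IV}.

\section{Notation and geometry}\label{s:geometry}

\subsection{Norms}\label{ss:norms}
The notation $\lesssim$ hides constants that depend only on $a$, $G$ and the indices of the norms. The components $\alpha_\pm$ have spin weight $\pm1$. Thus they are smooth sections of line bundles over $\mathbb S^2$, tensored with $\mathfrak g$, and expressions involving $\cot\theta$ below are smooth operators between such bundles.

Let $\Omega_1,\Omega_2,\Omega_3=\partial_\varphi$ be the generators of rotations, acting by Lie derivatives. Let $\dd$ stand for any of $\partial_\tau$, $x\partial_x$, $\Omega_1,\Omega_2,\Omega_3$. A \emph{b-operator} is a polynomial in the $\dd$ with variable coefficients. Define
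\[
\|u\|_{X^k_\beta}^2=\sum_{j\le k}\int x^{2\beta}|\dd^ju|^2\,\frac{dx}{x}\,dS\,d\tau,\qquad
\|u\|_{C^k_b}=\sum_{j\le k}\sup|\dd^ju| .
\]
Let $\|u\|_{U^k_\beta}$ be the supremum of the $X^k_\beta$ norms over boxes of unit size in $\tau$ and $\log x$, and write $U^k=U^k_0$. For $k\ge3$ and $j\le k$, the Sobolev inequalities on each box give
\begin{equation}\label{eq:prod}
\|x^\beta u\|_{C^{k-3}_b}\lesssim\|u\|_{U^k_\beta}\lesssim\|u\|_{X^k_\beta},\qquad
\|bu\|_{X^j_{\beta+\beta'}}\lesssim\|b\|_{U^k_\beta}\|u\|_{X^j_{\beta'}} .
\end{equation}
The product estimate also holds with $U$ in place of $X$. Writing $x^{-1}\int_0^xu\,dx=\int_0^1u(tx)\,dt$ shows that
\begin{equation}\label{eq:avg}
\Big\|x^{-1}\int_0^xu\,dx\Big\|_{U^k_\beta}\lesssim\|u\|_{U^k_\beta}\qquad(0\le\beta<1).
\end{equation}

\begin{lemma}[Traces on null infinity]\label{lem:trace}
If $u$ is smooth up to $\scri$, $k\ge2$ and $\delta<1/2$, then
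\[
\|u\|_{U^{k-1}}\lesssim\|u\|_{U^k_\delta}+\|\partial_xu\|_{U^{k-2}_\delta},\qquad
\|u\|_{H^{k-1}(\scri)}\lesssim\|u\|_{X^k_\delta}+\|\partial_xu\|_{X^{k-2}_\delta}.
\]
\end{lemma}
\begin{proof}
Extend $u$ in $\tau$ from the interval in question by a bounded extension operator. For Sobolev norms in $\tau$ and the angles,
\[
\big|\partial_x\|u\|_{H^{k-1}}^2\big|\le2\|u\|_{H^k}\|\partial_xu\|_{H^{k-2}} .
\]
Integrate over dyadic intervals in $x$ and sum, using $1-2\delta>0$. This bounds $\sup_x\|u\|_{H^{k-1}}$. Derivatives containing $x\partial_x$ are bounded directly by the norm of $\partial_xu$.
\end{proof}

\subsection{The null decomposition}
Put $\mu=x^2\Delta=1-2x+a^2x^2$ and $\mm_0=\partial_\theta+i(\sin\theta)^{-1}\partial_\varphi$. In the coordinates $(\tau,x,\theta,\varphi)$,
\begin{equation}\label{eq:frame}
\begin{gathered}
L=-\mu\partial_x+(8-4a^2x)T+2a\partial_\varphi,\qquad \Lb=x^2\partial_x+(2+4x)T,\\
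\mm=\mm_0+ia\sin\theta\,T .
\end{gathered}
\end{equation}
These form a frame up to both boundaries, and
\[
\hat g^{-1}(d\tau,d\tau)=a^2\sin^2\theta-(8-4a^2x)(2+4x)<0,\qquad \hat g^{-1}(dx,dx)=x^2\mu .
\]
Both boundaries are null, and future-directed causal curves cannot enter through them. Hence initial value problems on $\Mb$ need no boundary conditions.

The fields $L$ and $\Lb$ commute with $\mm$ and $\mb$. With a subscript $r$ denoting $d/dr$,
\begin{equation}\label{eq:brackets}
\begin{gathered}
[L,\Lb]=4rT-\Delta_r\Lb,\qquad [\mm,\mb]=\cot\theta\,(\mm-\mb)-4ia\cos\theta\,T,\\
2|p|^2T=L+\Delta\Lb+ia\sin\theta\,(\mm-\mb).
\end{gathered}
\end{equation}
Define the covariant Teukolsky operators
\begin{equation}\label{eq:PA}
\begin{aligned}
\PP^A_+&=-(D_L-r\mu)(D_{\Lb}+x)+D_\mm(D_{\mb}+\cot\theta)-2\bar pD_T,\\
\PP^A_-&=-(D_{\Lb}+x)(D_L+r-a^2x)+D_{\mb}(D_\mm+\cot\theta)+2\bar pD_T .
\end{aligned}
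\end{equation}
The singular terms combine to $\pm r(D_{\Lb}-2D_T)=\pm(xD_x+4D_T)$. Thus $\PP^A_\pm$ are wave operators for $\hat g$ with coefficients that are smooth on $\Mb$. For $A=0$ we write $\PP_s$. The operator $-x\PP_sx^{-1}$ is the Teukolsky operator of spin $s$, in the horizon-regular form used in \cite{Mi}.

\begin{lemma}[Null equations]\label{lem:null}
If $A$ solves \eqref{eq:YM}, then
\begin{equation}\label{eq:null}
\begin{aligned}
D_L\Psi&=p^2(D_{\mb}+\cot\theta)\frac{xu_+}{p},&
D_\mm\Psi&=p^2D_{\Lb}\frac{xu_+}{p},\\
D_{\Lb}\Psi&=-p^2(D_\mm+\cot\theta)\frac{xu_-}{p},&
D_{\mb}\Psi&=-p^2(D_L+\Delta_r)\frac{xu_-}{p},
\end{aligned}
\end{equation}
and, for $s=\pm1$,
\begin{equation}\label{eq:Teuk}
\PP^A_su_s=s[\rho,u_s].
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal F$ be the one of $\frac12(F\pm i{*F})$ for which $\mathcal F(L,\mb)=\mathcal F(\Lb,\mm)=0$. Its other components are
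\[
\mathcal F(L,\mm)=\alpha_+,\qquad\mathcal F(\Lb,\mb)=\alpha_-,\qquad\mathcal F(L,\Lb)=\mathcal F(\mb,\mm)=\rho .
\]
By \eqref{eq:YM} and the Bianchi identity, $d_A\mathcal F=0$. Evaluate this on $(L,\Lb,\mm)$ and use \eqref{eq:brackets}. The result is
\[
D_\mm\rho+\frac{2iar\sin\theta}{|p|^2}\rho=D_{\Lb}\alpha_++\frac{2r}{|p|^2}\alpha_+ .
\]
Since $xu_\pm/p=\alpha_\pm/|p|^2$, this is the equation for $D_\mm\Psi$. The triples $(L,\mm,\mb)$, $(\Lb,\mm,\mb)$ and $(L,\Lb,\mb)$ give the other three in the same way.

Now insert \eqref{eq:null} into the identities
\[
[D_L,D_\mm]\Psi=[\alpha_+,\Psi],\qquad [D_{\Lb},D_{\mb}]\Psi=[\alpha_-,\Psi].
\]
Use $Lp=\Delta$, $\Lb p=-1$, $\mm p=\mb p=ia\sin\theta$ and the last identity of \eqref{eq:brackets}. No covariant derivatives need to be interchanged, and the left sides become $-xp\,\PP^A_+u_+$ and $xp\,\PP^A_-u_-$. The right sides are $xp\,[u_\pm,\rho]$.
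\end{proof}

\subsection{Regularity and the choice of gauge}
The metric $\hat g$ extends slightly beyond both boundaries. So do the data, because the constraint is an ODE in $x$ for one component of $\mathbf E$. The Cauchy development of the extended slice contains $\Mb\cap\{\tau\ge0\}$. Chru\'sciel and Shatah \cite{CS} proved that smooth Yang--Mills data have a global smooth solution on any globally hyperbolic $4$-manifold. Hence there is a smooth solution on $\Mb\cap\{\tau\ge0\}$.

In the gauge $A(T)=0$, the pair $(A,F)$ solves a semilinear symmetric hyperbolic system. The usual energy estimate shows that $A$ and its derivatives of order at most $N+3$ are $O(\epsilon)$ on $0\le\tau\le2$. Now apply the gauge transformation that equals the identity on $\scri$ and removes the $dx$ component. From here on,
\begin{equation}\label{eq:gauge}
A=A_\tau\,d\tau+\sA,\qquad A_\tau|_{\scri}=0,
\end{equation}
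where $\sA$ is a $1$-form on $\mathbb S^2$ depending on $(\tau,x)$. On $0\le\tau\le2$, this connection and its derivatives of order at most $N+2$ are $O(\epsilon)$.

For a connection in the gauge \eqref{eq:gauge} and a function $\rho$, define
\begin{equation}\label{eq:N}
\NN=\|\sA\|_{U^N}+\|(\partial_xA_\tau,\rho)\|_{U^{N-1}}+\|(\partial_xA_\tau,\ \partial_\tau\sA-\slashed dA_\tau,\ \rho)\|_{U^N_\delta},
\end{equation}
where $\slashed d$ is the differential on $\mathbb S^2$. If $\NN\le1$, then \eqref{eq:prod} and \eqref{eq:avg} give
\begin{equation}\label{eq:Ncons}
\|A_\tau\|_{U^N}+\|A_\tau/x\|_{U^{N-1}}+\|F(T,\cdot)\|_{U^N_\delta}\lesssim\NN .
\end{equation}
In \eqref{eq:PA}, the only derivative that is not a b-operator is the term $\partial_x$ in $L$. In the expansion of $\PP^A_s-\PP_s$ it carries a factor $x$, or is multiplied by $A(\Lb)=(2+4x)A_\tau$, or acts on $A(\Lb)$. Consequently
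\begin{equation}\label{eq:B}
\PP^A_s-s\ad\rho=\PP_s+B,
\end{equation}
where $B$ is a first-order b-operator whose coefficients are $O(\NN)$ in $U^{N-1}$, and hence in $C^{N-4}_b$.

\section{The charge and the connection}\label{s:charge}
In this section we prove core estimate \eqref{II}. All norms are taken over $0\le\tau\le\tau_*$. We assume $\NN\le\epsilon_1$ and, as \eqref{I} permits, $\XX\le1$. We abbreviate
\[
\EE=\epsilon+\XX+\NN^2,\qquad\zeta=D_{\mb}\Psi .
\]

\subsection{Derivatives of the middle component}
\begin{lemma}\label{lem:DPsi}
For $j\in\{0,1\}$ and $n\le N-2$,
\begin{gather}
\|(D_L\Psi,D_{\Lb}\Psi,D_\mm\Psi,x\zeta)\|_{X^{N-1}_\delta}\lesssim\XX,\label{eq:D1}\\
\|\jt^j(\zeta,\partial_xu_-)\|_{X^n_\delta}\lesssim\|\jt^ju_+\|_{X^{n+2}_{\delta+1}}+\|\jt^ju_-\|_{X^{n+2}_\delta},\label{eq:D2}\\
\|\partial_x\Psi\|_{X^{N-2}_\delta}+\|u_-\|_{U^{N-1}}+\|u_-\|_{H^{N-1}(\scri)}+\|\zeta\|_{H^{N-3}(\scri)}\lesssim\XX .\label{eq:D3}
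\end{gather}
\end{lemma}
\begin{proof}
Expand \eqref{eq:null}. The quantities $D_L\Psi$ and $D_\mm\Psi$ are obtained by applying first-order b-operators to $u_+$. The quantities $D_{\Lb}\Psi$ and $\zeta-xp\mu\,\partial_xu_-$ are obtained in the same way from $u_-$. The coefficients are bounded in $U^N$, which proves \eqref{eq:D1}.

Since $[L,\mb]=0$,
\[
D_L\zeta=D_{\mb}D_L\Psi+[\bar\alpha_+,\Psi].
\]
Thus $D_L\zeta$ is bounded in each $X^n_\beta$ by $\|u_+\|_{X^{n+2}_\beta}$. For $x\le x_+/2$, equation \eqref{eq:frame} expresses $\partial_x\zeta$ through $D_L\zeta$ and first-order b-operators applied to $\zeta$. By Hardy's inequality,
\[
\|\zeta\|_{X^n_\delta}\lesssim\|x\partial_x\zeta\|_{X^n_\delta}+\|x\zeta\|_{X^n_\delta}
\lesssim\|D_L\zeta\|_{X^n_{\delta+1}}+\|x\zeta\|_{X^{n+1}_\delta}.
\]
The same holds with the weight $\jt$. This proves \eqref{eq:D2} for $\zeta$, and hence for $\partial_xu_-$.

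All the frame components of $D\Psi$ are now $O(\XX)$ in $X^{N-2}_\delta$, so $\partial_x\Psi=D_x\Psi$ is too. Also $\|\partial_x\zeta\|_{X^{N-3}_\delta}\lesssim\XX$. Lemma \ref{lem:trace}, applied to $u_-$ and to $\zeta$, completes the proof.
\end{proof}

\subsection{The charge}
On $\scri$, put
\[
\Phi=\Psi+\tfrac i2a\sin\theta\,u_-,\qquad w=D_{\mb_0}\Phi,\qquad\eth=D_{\mm_0}+\cot\theta .
\]
There $\Lb=2T$ and $A_\tau=0$. The definition of $u_-$ and the equation for $D_{\Lb}\Psi$ become
\begin{equation}\label{eq:scri}
2\partial_\tau\sA(\mb_0)=u_-,\qquad2\partial_\tau\Phi=-\eth u_- .
\end{equation}
The difference $w-\zeta$ involves only $u_-$ and its first derivatives along $\scri$. By \eqref{eq:D3},
\begin{equation}\label{eq:w}
\|w\|_{H^{N-3}(\scri)}\lesssim\XX .
\end{equation}

\begin{lemma}[Bound for the middle component]\label{lem:Psi}
$\|\Psi\|_{U^N_\delta}+\|\Psi\|_{U^{N-1}}\lesssim\EE$.
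\end{lemma}
\begin{proof}
The adjoint of $\eth$ on $\mathbb S^2$ is $-D_{\mb_0}$. So \eqref{eq:scri} gives
\[
\partial_\tau\|\Phi\|_{L^2(\mathbb S^2)}^2=\Re\langle u_-,w\rangle_{L^2(\mathbb S^2)} .
\]
The right side is quadratic in quantities that are square integrable in time. Hence $\sup_\tau\|\Phi\|_{L^2}\lesssim\epsilon+\XX$. Integrating $\partial_x\Psi$ from $\scri$ and using \eqref{eq:D3} gives $\|\Psi\|_{U^0}\lesssim\EE$.

By \eqref{eq:brackets}, each of $T$, $x\partial_x$ and $\mm_0$ is a combination of $L$, $\Lb$, $\mm$ and $x\mb$ with smooth coefficients. By \eqref{eq:D1} and \eqref{eq:prod},
\[
\|(\partial_\tau\Psi,\ x\partial_x\Psi,\ \mm_0\Psi)\|_{U^{N-1}_\delta}\lesssim\XX+\NN^2 .
\]
Since $\mm_0$ is elliptic on $\mathbb S^2$, it follows that $\|\Psi\|_{U^N_\delta}\lesssim\EE$. The bound in $U^{N-1}$ then follows from Lemma \ref{lem:trace} and \eqref{eq:D3}.
\end{proof}

\subsection{The connection}
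A bound in $U^k$ for a function that is smooth up to $\scri$ implies the same bound for its trace in $H^k(J\times\mathbb S^2)$, for every unit interval $J$ in $\tau$. To see this, let the box tend to $x=0$.

\begin{lemma}[The connection on null infinity]\label{lem:Ascri}
For every unit interval $J\subset[0,\tau_*]$, one has $\|\sA|_{\scri}\|_{H^N(J\times\mathbb S^2)}\lesssim\EE$.
\end{lemma}
\begin{proof}
Derivatives containing $\partial_\tau$ are bounded by \eqref{eq:scri} and \eqref{eq:D3}. For the purely angular derivatives, differentiate $w$ using \eqref{eq:scri}:
\[
\partial_\tau w=\mathcal Su_-,\qquad\mathcal S=-\tfrac12\big(D_{\mb_0}\eth+\ad\Phi\big).
\]
When $\sA$ and $\Phi$ vanish, $2\mathcal S$ has eigenvalues $\ell(\ell+1)$ with $\ell\ge1$ on functions of spin weight $-1$. At each time,
\[
\|\sA\|_{H^{N-1}(\mathbb S^2)}+\|\Phi\|_{H^{N-2}(\mathbb S^2)}\lesssim\NN .
\]
So if $\epsilon_1$ is small, $\mathcal S:H^j\to H^{j-2}$ has a uniformly bounded inverse for $j=N-1$ and $j=N$. By \eqref{eq:scri}, its time derivative satisfies $\|\dot{\mathcal S}\|_{H^{N-1}\to H^{N-2}}\lesssim\|u_-\|_{H^{N-1}(\mathbb S^2)}$. Now
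\[
2\partial_\tau\sA(\mb_0)=\mathcal S^{-1}\partial_\tau w=\partial_\tau(\mathcal S^{-1}w)+\mathcal S^{-1}\dot{\mathcal S}\mathcal S^{-1}w .
\]
Integrating in time gives, with norms on $\mathbb S^2$,
\[
\|\sA(\tau)\|_{H^N}\lesssim\epsilon+\|w(\tau)\|_{H^{N-2}}+\int_0^{\tau}\|u_-\|_{H^{N-1}}\|w\|_{H^{N-3}}\,d\tau' .
\]
The integral is $O(\XX^2)$ by \eqref{eq:D3} and \eqref{eq:w}. The $L^2(J)$ norm of the second term is $O(\|\Phi\|_{H^{N-1}(J\times\mathbb S^2)})$, which is $O(\EE)$ by Lemma \ref{lem:Psi} and \eqref{eq:D3}.
\end{proof}

\begin{prop}
Core estimate \eqref{II} holds.
\end{prop}
\begin{proof}
By Lemma \ref{lem:Psi}, all components of $F$ are $O(\EE)$ in $U^N_\delta$. By the same lemma and \eqref{eq:D3}, $\rho$ and $\alpha_-$ are $O(\EE)$ in $U^{N-1}$. By \eqref{eq:brackets}, $\alpha_+$ enters $F(T,\cdot)$ only with a factor $x^2$. Hence $\partial_xA_\tau=F(\partial_x,T)$ is $O(\EE)$ in $U^{N-1}$ as well as in $U^N_\delta$.

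The form $\partial_\tau\sA-\slashed dA_\tau$ differs from the angular part of $F(T,\cdot)$ by $[A_\tau,\sA]$, which is $O(\NN^2)$ in $U^N$. Finally, $\sA-\sA|_{\scri}$ is the angular part of $\int_0^xF(\partial_x,\cdot)\,dx$. Thus $\|\sA\|_{U^N}\lesssim\EE$ by \eqref{eq:avg} and Lemma \ref{lem:Ascri}.
\end{proof}

\section{Estimates for the covariant Teukolsky equation}\label{s:twisted}
In this section we assume \eqref{III} and \eqref{IV} and prove \eqref{I}. Applying \eqref{IV} with $k=N$ would need more derivatives of $A$ than $\NN$ controls. We therefore apply it with $k=3$, to covariant time derivatives.

\begin{prop}\label{prop:twisted}
Let $A$ be a smooth connection on $\Mb$ satisfying \eqref{eq:gauge}, and let $\rho$ be a smooth function. Suppose that both have compact support in $\tau$ and that $\NN$, taken over all $\tau$, is sufficiently small. Then for $u\in\mathscr C$ and $f=(\PP^A_s-s\ad\rho)u$,
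\[
\|u\|_{X^N_\delta}\lesssim\|f\|_{X^N_\delta}.
\]
\end{prop}
\begin{proof}
Let $\mathcal R=[\PP^A_s-s\ad\rho,D_T]$. For each vector field $V$ occurring in \eqref{eq:PA}, one has $[D_V,D_T]=\ad F(V,T)$. In particular $F(\Lb,T)=x^2F(\partial_x,T)$, and this factor compensates for the $\partial_x$ in $L$. Hence $\mathcal R$ is a first-order b-operator. Its coefficients are built from $A$, from $F(T,\cdot)$ and its first derivatives, and from $D_T\rho$. By \eqref{eq:Ncons}, they are $O(\NN)$ in $U^{N-1}_\delta$.

The function $u'=D_T^{N-3}u$ belongs to $\mathscr C$, and with $B$ as in \eqref{eq:B},
\[
(\PP_s+B)u'=D_T^{N-3}f+\sum_{j=0}^{N-4}D_T^j\,\mathcal R\,D_T^{N-4-j}u .
\]
By \eqref{eq:prod}, each term of the sum is $O(\NN\|u\|_{X^N_\delta})$ in $X^3_{2\delta}$. Since $2\delta<1$, we may apply \eqref{IV} with $k=3$ and $\beta=2\delta$. Replacing $D_T$ by $\partial_\tau$ costs another term of the same size, so
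\[
\|\partial_\tau^Nu\|_{X^0_{2\delta}}\lesssim\|f\|_{X^N_\delta}+\NN\|u\|_{X^N_\delta}.
\]
Now apply \eqref{III} with $k=N$ and $\beta=\delta$. Since $\|Bu\|_{X^{N-1}_\delta}\lesssim\NN\|u\|_{X^N_\delta}$, we obtain
\[
\|u\|_{X^N_\delta}\lesssim\|f\|_{X^N_\delta}+\NN\|u\|_{X^N_\delta}.
\]
The last term is finite and can be absorbed.
\end{proof}

\begin{prop}
Core estimate \eqref{I} holds.
\end{prop}
\begin{proof}
Cut off $(A,\rho)$ smoothly in $\tau<1/2$. Extend it past $\tau_*$ by Seeley's formula \cite{Se},
\[
\sum_lc_l\,\sigma_l^*(\chi A,\chi\rho),\qquad\sigma_l(\tau)=\tau_*-2^l(\tau-\tau_*),
\]
where $\chi(\tau)$ is $1$ near $\tau_*$ and $0$ for $\tau\le\tau_*-1$. Pull-backs commute with $d$ and preserve \eqref{eq:gauge}, and \eqref{eq:N} involves only $A$, $dA$ and $\rho$. So the modified pair $(\tilde A,\tilde\rho)$ is smooth, has compact support in $\tau$, and has norm $O(\NN)$.

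Let $\chi_0(\tau)$ vanish for $\tau\le1/2$ and equal $1$ for $\tau\ge1$. Put $f=[\PP^A_s,\chi_0]u_s$. This is supported in $1/2\le\tau\le1$, so $\|f\|_{X^N_\delta}\lesssim\epsilon$. The forward solution of
\[
(\PP^{\tilde A}_s-s\ad\tilde\rho)\tilde u=f
\]
is smooth on $\Mb$ and belongs to $\mathscr C$. By \eqref{eq:Teuk} and uniqueness, $\tilde u=\chi_0u_s$ for $\tau\le\tau_*$. Proposition \ref{prop:twisted} gives $\|\tilde u\|_{X^N_\delta}\lesssim\epsilon$, and the interval $[0,1]$ is covered by the local bound.
\end{proof}

\section{Fourier-spectral analysis of the Teukolsky equation}\label{s:Fourier}
This section proves \eqref{III} and \eqref{IV}. Throughout, $s=\pm1$, $k\ge3$ and $0<\beta<2+s$ are fixed, and a prime denotes $\partial_x$.

\subsection{The transform}
On functions proportional to $e^{-i\omega\tau+im\varphi}$ with $\omega$ real, the angular part of $-\PP_s$ is the self-adjoint operator
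\[
\mathcal A=-\sum_l\Omega_l^2+a^2\omega^2\sin^2\theta-2am\omega+2sa\omega\cos\theta .
\]
Let $\Lambda$ denote an eigenvalue. The first term has eigenvalues $\ell(\ell+1)$ with $\ell\ge\max(1,|m|)$. Also, $\mathcal A-2sa\omega\cos\theta$ is the product of a first-order operator and its adjoint, by \eqref{eq:PA}. Hence
\begin{equation}\label{eq:Lambda}
\Lambda\ge-2|\omega|,\qquad\Lambda\ge\max(2,m^2)-2|a\omega|(|m|+1).
\end{equation}
Put $\lambda^2=1+\omega^2+m^2+|\Lambda|$. For functions of $x$, put
\[
\|u\|_{k,\beta}^2=\sum_{n\le k}\lambda^{2(k-n)}\int_0^{x_+}x^{2\beta}|x^nu^{(n)}|^2\,\frac{dx}x .
\]
For large $C$, the operator $\mathcal A+C(1+\omega^2)$ is elliptic with parameter $\omega$. So $\|u\|^2_{X^k_\beta}$ is equivalent to the integral in $\omega$, and sum in $(m,\Lambda)$, of these squared norms.

Let $K=(r^2+a^2)\omega-am$. Fix a smooth function $h(x)$ equal to $1$ near $0$ and to $-1$ near $x_+$. There is a real phase $\phi$, smooth on $[0,x_+]$ and linear in $(\omega,m)$, such that conjugation by $e^{i\phi}$ turns $L$ and $\Lb$ into
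\[
-\mu\partial_x-i(1-h)K\qquad\text{and}\qquad x^2\partial_x-i(1+h)K/\Delta .
\]
This conjugation replaces the norms by equivalent ones. Substituting in \eqref{eq:PA}, we find that $\PP_s$ becomes
\begin{equation}\label{eq:L0}
\LL_0=\ca\,\partial_x^2+(\cb-2i\ck)\partial_x+\cd+\cc-\Lambda,
\end{equation}
where
\[
\ca=x^2\mu,\quad\cb=2(1+s)x\mu+(1-s)x^2\mu',\quad\ck=hx^2K,\quad\cd=(1-h^2)K^2/\Delta .
\]
The coefficient $\cc$ is smooth on $[0,x_+]$. Its real part is independent of the frequency, its imaginary part is linear in $(\omega,m)$, and $\cc(0)=s(s+1)-4is\omega$.

With $Y=\ca\xi-\ck$, the principal symbol of $-\LL_0$ is
\[
\cp=\ca\xi^2-2\ck\xi-\cd+\Lambda=Y^2/\ca-K^2/\Delta+\Lambda .
\]
Its anti-symmetric part has leading symbol $-i\Gamma$, where $\Gamma=(\cb-\ca')\xi+\ck'+\Im\cc$. Changing $h$ only translates the variable $\xi$ in $Y$ and $\Gamma$. Computing with $h=0$ gives
\begin{equation}\label{eq:Gamma}
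\Gamma|_{Y=0}=s\,(2K_r-K\Delta_r/\Delta).
\end{equation}

We quote two results. In this notation, the usual outgoing boundary conditions at a real frequency $\omega\neq0$ say that $u$ is smooth on $[0,x_+]$.

\begin{theorem}\label{thm:known}
Let $|a|<1$.
\begin{enumerate}
\item \textup{(Mode stability \cite{Wh,AMPW}, \cite[Theorem 1.1]{TdC}.)} If $\omega\in\mathbb R\setminus\{0\}$, then $\LL_0u=0$ has no nonzero outgoing solution.
\item \textup{(Millet \cite{Mi}; see \S1.2 there for a summary.)} Let $f$ be smooth with compact support in $\Mb\cap\{x>0\}$. The forward solution of $\PP_su=f$ is $(2\pi)^{-1}\int_{\mathbb R}e^{-i\omega\tau}R(\omega)\hat f(\omega)\,d\omega$, where for $\omega\ne0$ the function $R(\omega)\hat f(\omega)$ is the outgoing solution of the transformed equation.
\end{enumerate}
\end{theorem}

\subsection{The orbiting null geodesics and the commutator}\label{ss:trap}
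With $z=r-1$, a computation gives
\[
\partial_r\frac{K}{\sqrt\Delta}=\frac{z}{\Delta^{3/2}}\big(\omega\,G_0(z)+am\big),\qquad
G_0(z)=z^2-3+a^2-\frac{2(1-a^2)}{z}.
\]
The function $G_0$ has positive derivative, and $\omega G_0+am=-K(r_+)$ at $r=r_+$. There are thus two cases.
\begin{itemize}
\item If $\omega K(r_+)>0$, then $K^2/\Delta$ tends to infinity at both ends. It has one critical point, which is a nondegenerate minimum. Call the minimum value $\Lambda_c>0$ and its location $x_c$. By \eqref{eq:Gamma}, $\Gamma=0$ at the point $x=x_c$, $Y=0$.
\item If $\omega K(r_+)\le0$, then $\inf K^2/\Delta=0$. Either $K\equiv0$, or $K/\sqrt\Delta$ has nonvanishing derivative on $r>r_+$.
\end{itemize}

By \eqref{eq:Lambda}, as $\lambda\to\infty$ every limit of $(\omega/\lambda,m/\lambda,\Lambda/\lambda^2)$ lies in the compact set
\[
\mathcal Z=\big\{\omega^2+m^2+\Lambda=1,\ \Lambda\ge\max(0,m^2-2|am\omega|)\big\}.
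\]
On $\mathcal Z$, if $\Lambda=0$ then $\omega K(r_+)\ge(r_+^2-a^2)\omega^2>0$. By compactness, with $\Lambda_+=\max(\Lambda,0)$, all frequencies satisfy
\begin{equation}\label{eq:lam}
\lambda^2\lesssim1+\Lambda_++\lambda|K(r_+)| .
\end{equation}

Call a point of $\mathcal Z$ \emph{trapped} if $\omega K(r_+)>0$ and $\Lambda=\Lambda_c$. The trapped points lie in $\mathcal Z\cap\{\Lambda\le\inf K^2/\Delta\}$. This set is closed and is contained in $\{\omega K(r_+)>0\}$. Hence there are $c_0>0$ and a compact interval $J_0\subset\{t:at<r_+^2+a^2\}$ such that trapped points have $|\omega|>c_0$ and have $m/\omega$ in the interior of $J_0$. Let
\[
\mathcal K=\{(\omega,m,\Lambda):|\omega|\ge\max(2,c_0\lambda),\ m/\omega\in J_0\}.
\]
Choose symbols $\chi_1,\chi_2$ of order zero in $(\omega,m)$ with the following properties. The symbol $\chi_2$ equals $1$ when $|\omega|\ge2$ and $m/\omega\in J_0$. The symbol $\chi_1$ equals $1$ on the support of $\chi_2$. On the support of $\chi_1$, one has $|\omega|\ge1$, and $m/\omega$ lies in a compact subset of $\{t:at<r_+^2+a^2\}$.

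On the support of $\chi_1$, the polynomial $x^4(K^2-\Lambda_c\Delta)$ is positive on $[0,x_+]$ except for a double zero at $x_c$. Let $Y_c$ be its smooth square root with $Y_c(0)=-\omega$. Then $Y_c=-\ck$ at both ends. The number $\varkappa=Y_c'(x_c)$ has the sign of $\omega$, and $|\varkappa|\sim|\omega|$. Define
\[
\xi_c=\frac{Y_c+\ck}{\ca},\qquad\cq=\chi_1\Big(i\xi_c+\frac{\varkappa-Y_c'-\Gamma(x,\xi_c)}{2Y_c}\Big).
\]
Near the ends $\xi_c=\Lambda_c/(\ck-Y_c)$, and the numerator in the second term of $\cq$ vanishes at $x_c$. So $\cq$ is a symbol of order one in $(\omega,m)$, smooth in $x\in[0,x_+]$. It does not depend on $\Lambda$.

Put $\ce=\ca(\cq'+\cq^2)+(\cb-2i\ck)\cq+\cd+\cc$. Then
\begin{gather}
\LL_0=(\ca\partial_x+\cb-2i\ck+\ca\cq)(\partial_x-\cq)+\ce-\Lambda,\label{eq:factor}\\
(\partial_x-\cq)\LL_0=\LL_1(\partial_x-\cq)+\ce',\label{eq:comm}
\end{gather}
where
\[
\LL_1=\LL_0+\ca'\partial_x+\cb'-2i\ck'+\ca'\cq+2\ca\cq' .
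\]
In general $\ce=O(1+\omega^2+m^2)$ with all its derivatives in $x$. Where $\chi_1=1$, the choice of $\cq$ gives
\begin{equation}\label{eq:e}
\Im\ce=\varkappa,\qquad\Re\ce=\Lambda_c+O(1),\qquad\ce'=O(1),
\end{equation}
again with all derivatives. There, along $\xi=\xi_c$, the symbol $\Gamma$ of $\LL_1$ exceeds that of $\LL_0$ by $2Y_c'$. So at the orbiting null geodesics,
\begin{equation}\label{eq:damp}
\Gamma[\LL_1]=2\varkappa\qquad\text{at }x=x_c,\ Y=0 .
\end{equation}

For $j=0,1$, set $\sigma=s+j$ and $\gamma=\beta+j$. Both operators $\LL_j$ have the form \eqref{eq:L0}, with the same $\ca,\ck,\cd$ and with coefficients $\cb_j,\cc_j$ satisfying
\begin{equation}\label{eq:class}
\begin{gathered}
\cb_j=(2\sigma+2)x+O(x^2),\qquad\cb_j(x_+)=(1-s+j)\,\ca'(x_+),\\
\cc_j(0)=\sigma(\sigma+1)+O(|\omega|),\qquad\cc_j=O(\lambda)\text{ in }C^\infty[0,x_+].
\end{gathered}
\end{equation}

\subsection{Estimates near null infinity and the horizon}
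\begin{lemma}\label{lem:ends}
There is a compact interval $I\subset(0,x_+)$ such that, for $j=0,1$, all frequencies, and all $u\in C^\infty[0,x_+]$,
\[
\|u\|_{k,\gamma}\lesssim\|\LL_ju\|_{k-1,\gamma}+\lambda^k\|u\|_{L^2(I)} .
\]
\end{lemma}
\begin{proof}
Let $f=\LL_ju$. On compact subintervals of $(0,x_+)$ the estimate follows from the equation and interpolation. After cutting off, it is enough to prove $\|u\|_{k,\gamma}\lesssim\|f\|_{k-1,\gamma}$ for $u$ supported sufficiently near one end. There $\cd=0$.

\emph{Step 1: Null infinity.} Let $u$ be supported in $x<x_1$. Write $u_n=x^nu^{(n)}$ and $\|\cdot\|=\|\cdot\|_{0,\gamma}$. For $n\le k-1$, put $\kappa=\gamma+n$ and $c_n=(\sigma+n)(\sigma+n+1)$. By \eqref{eq:class}, $v=u^{(n)}$ satisfies
\begin{gather*}
\ca v''+(\cb_j+n\ca'-2i\ck)v'+(c_n-\Lambda)v=x^{-n}g_n,\\
|g_n|\lesssim|x^nf^{(n)}|+|\omega||u_n|+x\lambda\sum_{l\le n}|u_l| .
\end{gather*}
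Multiply by $x^{2\kappa}\bar v'$, take the real part and integrate in $x$. Also multiply by $x^{2\kappa}\bar v$, take the imaginary part and integrate. Since $\ck=\omega+O(x^2\lambda)$, the results are
\begin{gather}
\big|(2\sigma+1+n-\gamma)\|u_{n+1}\|^2+\kappa(\Lambda-c_n)\|u_n\|^2\big|\lesssim\big(x_1\|u_{n+1}\|+\|g_n\|\big)\|u_{n+1}\|,\label{eq:rp}\\
|\omega|\,\|u_n\|^2\lesssim x_1\big(\|u_{n+1}\|+\lambda\|u_n\|+\|g_n\|\big)\|u_n\| .\label{eq:flux}
\end{gather}
Let $S=\|f\|_{k-1,\gamma}+x_1^{1/2}\|u\|_{k,\gamma}$. Multiplying \eqref{eq:flux} by $|\omega|\lambda^{2(k-1-n)}$ shows that
\[
\lambda^{k-1-n}\big(|\omega|\,\|u_n\|+\|g_n\|\big)\lesssim S .
\]

Take $n=k-1$, so that $c_n\ge2$. By \eqref{eq:Lambda}, $\Lambda\ge2-\eta-C_\eta\omega^2$ for every $\eta>0$. Hardy's inequality gives $\kappa\|u_n\|\le\|u_{n+1}\|$. So the expression inside the absolute value in \eqref{eq:rp} is at least
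\[
\kappa^{-1}\big(2-\eta-(\beta-s)(\beta-s-1)\big)\|u_k\|^2-C\omega^2\|u_{k-1}\|^2 .
\]
Since $-1<\beta-s<2$, the first coefficient is positive for small $\eta$. Hence $\|u_k\|\lesssim S$.

Next take $n=0$. By \eqref{eq:rp} and Hardy's inequality, $|\Lambda|\|u\|^2\lesssim\|u_1\|^2+\|g_0\|^2$. Since $\lambda^2\lesssim1+\omega^2+|\Lambda|$, this gives $\lambda^k\|u\|\lesssim\lambda^{k-1}\|u_1\|+S$. Interpolation in the variable $\log x$ yields $\|u\|_{k,\gamma}\lesssim\|u_k\|+S\lesssim S$. For small $x_1$, the claim follows.

\emph{Step 2: The horizon.} Let $y=x_+-x$ and let $u$ be supported in $y<y_1$. The weight is irrelevant here, so we drop it from the notation. By \eqref{eq:Lambda}, we may replace $\Lambda$ by $\Lambda_+$ and move the difference into $\cc_j$.

Differentiate the equation $k-1$ times, multiply by $\partial_y^k\bar u$, take the real part and integrate. The coefficient of $|\partial_y^ku|^2$ is
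\[
(k-s+j-\tfrac12)|\ca'(x_+)|+O(y)>0,
\]
and the only boundary term is $\frac12\Lambda_+|\partial_y^{k-1}u|^2\ge0$ at $y=0$. Thus $\|\partial_y^ku\|\lesssim\|f\|_{k-1}+\lambda\|u\|_{k-1}$. By interpolation,
\[
\|u\|_k\lesssim\|f\|_{k-1}+\lambda^k\|u\| .
\]
Now multiply the undifferentiated equation by $y\,\partial_y\bar u$ and take the real part. Also multiply it by $y\bar u$ and take the imaginary part. Integrating gives
\[
\big(\Lambda_++\lambda|K(r_+)|\big)\|u\|^2\lesssim y_1\big(\|u\|_1^2+\|f\|^2\big).
\]
Together with \eqref{eq:lam} and $\|u\|\lesssim y_1\|\partial_yu\|$, this shows that $\lambda^k\|u\|\lesssim y_1^{1/2}(\|u\|_k+\|f\|_{k-1})$. For small $y_1$, the claim follows.
\end{proof}

\subsection{Estimates at fixed frequency}
\begin{lemma}\label{lem:fixed}
Let $u\in C^\infty[0,x_+]$.
\begin{enumerate}
\item Fix $\lambda_0$. If $\lambda\le\lambda_0$ or $(\omega,m,\Lambda)\notin\mathcal K$, then $\|u\|_{k,\beta}\le C_{\lambda_0}\|\LL_0u\|_{k-1,\beta}$.
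\item For all frequencies, $\|u\|_{k,\beta+1}\lesssim\|\LL_1u\|_{k-1,\beta+1}+\|u\|_{L^2(I)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If either estimate fails, there is a sequence of frequencies and functions with $\|u_n\|_{k,\gamma}=\lambda_n^k$ for which the right side is $o(\lambda_n^k)$. By Lemma \ref{lem:ends},
\begin{equation}\label{eq:mass}
\liminf\|u_n\|_{L^2(I)}>0 .
\end{equation}
We pass to subsequences freely.

\emph{Step 1: Bounded frequencies.} Suppose that $\lambda_n$ is bounded. In case (2), this contradicts \eqref{eq:mass} at once. In case (1), the frequencies converge, and the $u_n$ converge locally to some $u\neq0$ with $\LL_0u=0$ and $\|u\|_{k,\beta}<\infty$.

The horizon is a regular singular point, with exponents $0$ and $s+it$ for some real $t$. A solution that is not smooth there fails to be in $H^2$. So $u$ is smooth at $x_+$.

If $\omega\ne0$, then at $x=0$ one solution is smooth, and every other solution satisfies $|x^ku^{(k)}|\sim x^{-2s-k}$. The latter have infinite norm, because $\beta<2+s\le k+2s$. So $u$ is outgoing, contrary to Theorem \ref{thm:known}(1).

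If $\omega=0$, then $\Lambda=\ell(\ell+1)$ with $\ell\ge1$. After the phase $\phi$ is removed, $Q=xu$ satisfies
\[
\Delta Q_{rr}+\big((1-s)\Delta_r+2iam\big)Q_r+\big(1-s-\ell(\ell+1)\big)Q=0 .
\]
Differentiating $\ell+s$ times shows that $R=\partial_r^{\ell+s+1}Q$ solves
\[
\Delta R_r+\big((\ell+1)\Delta_r+2iam\big)R=0 .
\]
So $|R|$ is a multiple of $\Delta^{-\ell-1}$, and smoothness at $r_+$ forces $R=0$. Thus $Q$ is a polynomial, and its leading term shows that its degree is $\ell+s$. Then $|u|\sim x^{-\ell-s-1}$, which has infinite norm because $\beta<2+s$.

\emph{Step 2: The defect measure.} Suppose that $\lambda_n\to\infty$. The normalised frequencies converge to a point of $\mathcal Z$, and $\cc_j/\lambda_n$ converges in $C^\infty$. From now on $\cp$, $Y$, $\ck$ and $\Gamma$ denote the normalised limits for $\LL_j$.

Locally in $(0,x_+)$, the functions $u_n$ and $u_n'/\lambda_n$ are bounded in $L^2$, and $\LL_ju_n=o(\lambda_n)$ in $L^2$. Let $\nu$ be a semiclassical defect measure of the sequence, with parameter $1/\lambda_n$ \cite[Chapter 5]{Zw}. It is nonzero by \eqref{eq:mass}, it is supported in $\{\cp=0\}$, and it satisfies
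\begin{equation}\label{eq:transport}
\int\big(Y\partial_x\psi-\tfrac12\partial_x\cp\,\partial_\xi\psi-\Gamma\psi\big)\,d\nu=0
\end{equation}
for all test functions $\psi(x,\xi)$. So on each nonconstant orbit of the Hamiltonian flow in $\{\cp=0\}$, the measure $\nu$ either vanishes or has a positive smooth density. Since $\|u_n\|_{k,\gamma}=\lambda_n^k$, we also have
\begin{equation}\label{eq:finite}
\int x^{2\gamma-1}|x\xi|^{2k}\,d\nu<\infty .
\end{equation}

Near an end at which $\ck\ne0$, the set $\{\cp=0\}$ has two branches, on which $Y\to\pm\ck$. Call the branch with $Y\to\ck$ \emph{incoming}. On it, $\xi=2\ck/\ca+O(1)$ and $\nu=n(x)\,dx$, where $(Yn)'=-\Gamma n$. If $n\neq0$, then
\[
n'/n=2(\ca'-\cb_j)/\ca+O(1).
\]
By \eqref{eq:class}, $n\sim x^{-4\sigma}$ at null infinity and $n\sim y^{2(s-j)}$ at the horizon. The first contradicts \eqref{eq:finite} because $\xi\sim x^{-2}$ and $\gamma<2+\sigma\le k+2\sigma$. The second contradicts it because $\xi\sim y^{-1}$ and $k\ge3$. Therefore $\nu$ vanishes on every orbit that contains an incoming branch.

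\emph{Step 3: Limits that are not trapped.} The set $\{\cp=0\}$ lies over $\{K^2/\Delta\ge\Lambda\}$. We use the two cases of subsection \ref{ss:trap}.

If $\omega K(r_+)>0$ and $\Lambda<\Lambda_c$, there are two orbits. Each joins the two ends, with $Y$ of constant sign. Since $\ck$ has opposite signs at the two ends, each orbit is incoming at one of them.

In every other untrapped case $\Lambda>0$. Each component of $\{K^2/\Delta\ge\Lambda\}$ is then an interval running from a simple turning point to an end at which $\ck\neq0$. The orbit over it contains both branches at that end.

So $\nu=0$, which is a contradiction. This proves (1), since a sequence outside $\mathcal K$ cannot have a trapped limit.

\emph{Step 4: Trapped limits.} It remains to treat $\LL_1$ when the limit is trapped, so that $\chi_1=1$ for large $n$. The set $\{\cp=0\}$ consists of the curves $Y=\pm Y_c$, which cross at the fixed point of the flow. Both halves of $Y=-Y_c$ contain incoming branches. So $\nu$ is carried by the curve $Y=Y_c$.

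In \eqref{eq:transport} take $\psi=\psi(x)\ge0$ with small support and $\psi(x_c)>0$, increasing for $x<x_c$ and decreasing for $x>x_c$. Then $\omega Y_c\psi'\le0$. By \eqref{eq:damp}, $\omega\Gamma>0$ on the part of the curve over the support of $\psi$. Hence $\nu$ vanishes near the fixed point. It then vanishes on both halves of the curve, which is again a contradiction.
\end{proof}

\subsection{Proof of the linear core estimates}
Define
\[
W_1=x(\partial_x-\cq),\qquad W_2=(1-\chi_2)(1+\omega^2+m^2)^{1/2}.
\]

\begin{lemma}\label{lem:W}
For all frequencies, $u\in C^\infty[0,x_+]$ and $f=\LL_0u$,
\begin{gather}
\|u\|_{k,\beta}\lesssim\|f\|_{k-1,\beta}+|\omega|^k\|u\|_{L^2(I)},\label{eq:fIII}\\
\|(u,W_1u,W_2u)\|_{k,\beta}\lesssim\|(f,W_1f,W_2f)\|_{k-1,\beta}.\label{eq:fIV}
\end{gather}
\end{lemma}
\begin{proof}
On $\mathcal K$ we have $\lambda\lesssim|\omega|$. So \eqref{eq:fIII} follows from Lemmas \ref{lem:ends} and \ref{lem:fixed}(1).

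Let $S$ be the right side of \eqref{eq:fIV}. Since $W_2$ is a number that vanishes on $\mathcal K$, Lemma \ref{lem:fixed}(1) gives $\|W_2u\|_{k,\beta}\lesssim S$. Apply Lemma \ref{lem:fixed}(2) to $v=(\partial_x-\cq)u$, using \eqref{eq:comm}. Where $\chi_1=1$ we have $\ce'=O(1)$. Elsewhere $\chi_2=0$, so $\ce'=O(\lambda W_2)$. In both cases
\begin{equation}\label{eq:W1}
\|W_1u\|_{k,\beta}\lesssim S+\|u\|_{k-1,\beta}\lesssim S+\lambda^{-1}\|u\|_{k,\beta}.
\end{equation}
It remains to show $\|u\|_{k,\beta}\lesssim S$. By Lemma \ref{lem:fixed}(1), we need only consider frequencies in $\mathcal K$ with $\lambda$ large. There $|\ce-\Lambda|\ge|\varkappa|\gtrsim\lambda$ by \eqref{eq:e}. So \eqref{eq:factor} gives
\[
\lambda|u|\lesssim|f|+|v'|+\lambda|v|\qquad\text{on }I .
\]
By Lemma \ref{lem:ends} and \eqref{eq:W1},
\[
\|u\|_{k,\beta}\lesssim S+\|W_1u\|_{k,\beta}\lesssim S+\lambda^{-1}\|u\|_{k,\beta}.
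\]
The last term is absorbed when $\lambda$ is large.
\end{proof}

\begin{prop}
Each $u\in\mathscr C$ belongs to $X^k_\beta$, and core estimates \eqref{III} and \eqref{IV} hold.
\end{prop}
\begin{proof}
Undo the conjugation by $e^{i\phi}$. Then $W_1-x\partial_x$ and $W_2$ are Fourier multipliers of order one in $(\tau,\varphi)$, depending smoothly on $x\in[0,x_+]$. In particular, the $W_i$ map $X^n_\beta$ to $X^{n-1}_\beta$. Write
\[
[u]_n=\|(u,W_1u,W_2u)\|_{X^n_\beta}.
\]

Let $u\in\mathscr C$ and $f=\PP_su$. If $f$ vanishes near $\scri$, then Theorem \ref{thm:known}(2), Lemma \ref{lem:W} and Plancherel's theorem give \eqref{III} and
\begin{equation}\label{eq:aniso}
[u]_k\lesssim[f]_{k-1}\lesssim\|f\|_{X^k_\beta}.
\end{equation}
In general, cut $f$ off near $\scri$. Since $\beta>0$, the cut-off functions converge to $f$ in every $X^n_\beta$. The corresponding forward solutions eventually agree with $u$ on each compact subset of $\{x>0\}$. So \eqref{III} and \eqref{eq:aniso} hold for all $u\in\mathscr C$, with finite norms.

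Let $B$ be a first-order b-operator with coefficients of size $\eta$ in $C^k_b$. We claim that
\begin{equation}\label{eq:WB}
\|[W_i,B]u\|_{X^{k-1}_\beta}\lesssim\eta\|u\|_{X^k_\beta}.
\end{equation}
The commutator of a first-order multiplier with a Lipschitz function is bounded on $L^2$ \cite{CM}. We apply this in $(\tau,\varphi)$ at each fixed $(x,\theta)$. The multipliers commute with $\partial_\tau$ and $\Omega_3$. Commuting one with $x\partial_x$ gives another first-order multiplier. The operators $\Omega_1\pm i\Omega_2$ shift $m$ by one, so commuting with them gives a multiplier of order zero times the same operator. By Leibniz's rule, $[W_i,b]$ is therefore bounded on $X^{k-1}_\beta$, with norm $O(\|b\|_{C^k_b})$, and $[W_i,\dd]$ maps $X^k_\beta$ to $X^{k-1}_\beta$. This proves \eqref{eq:WB}.

It follows that $[Bu]_{k-1}\lesssim\eta[u]_k$. By \eqref{eq:aniso},
\[
[u]_k\lesssim\|(\PP_s+B)u\|_{X^k_\beta}+\eta[u]_k .
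\]
For small $\eta$ this gives \eqref{IV}.
\end{proof}

Core estimates \eqref{I}--\eqref{IV} are now established. As explained in subsection \ref{ss:outline}, they give \eqref{eq:global} and Theorem \ref{thm:Mor}.

\section{Decay and the Coulomb limit}\label{s:decay}
From now on, norms are taken over $\tau\ge0$. By \eqref{eq:global}, $(\PP_s+B)u_s=0$, where the coefficients of $B$ are $O(\epsilon)$ in $C^{N-4}_b$.

\subsection{Decay of the extreme components}
\begin{lemma}\label{lem:decay}
For $j=0,1,2$,
\[
\|\jt^ju_+\|_{X^{N-6}_{\delta+j}}+\|\jt^2u_-\|_{X^{N-6}_\delta}+\|\jt(\zeta,\partial_xu_-)\|_{X^{N-6}_\delta}\lesssim\epsilon .
\]
\end{lemma}
\begin{proof}
Let $j\in\{1,2\}$ and $\psi(\tau)=\chi_0(\tau)\jt^j\chi(\tau/\tau_*)$. Here $\chi_0$ is as in section \ref{s:twisted}, and $\chi$ has compact support and equals $1$ on $[0,1]$. Then $\psi u_s\in\mathscr C$. The function $(\PP_s+B)(\psi u_s)$ is a combination of $\partial_xu_s$, $\dd u_s$ and $u_s$, with coefficients that are $O(\jt^{j-1})$ in $C^{N-4}_b$, uniformly in $\tau_*$. Apply \eqref{IV} and let $\tau_*\to\infty$. For $3\le k\le N-4$ and the finitely many weights $\beta<2+s$ used below,
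\[
\|\jt^ju_s\|_{X^k_\beta}\lesssim\epsilon+\|\jt^{j-1}u_s\|_{X^{k+1}_\beta}+\|\jt^{j-1}\partial_xu_s\|_{X^k_\beta}.
\]

For $s=1$, use $\partial_x=x^{-1}(x\partial_x)$ and take $\beta=\delta+1$, then $\beta=\delta+2$. This gives
\[
\|\jt u_+\|_{X^{N-4}_{\delta+1}}\lesssim\epsilon,\qquad\|\jt^2u_+\|_{X^{N-5}_{\delta+2}}\lesssim\epsilon .
\]
For $s=-1$, take $\beta=\delta$. The unweighted case of \eqref{eq:D2} gives $\|\jt u_-\|_{X^{N-4}_\delta}\lesssim\epsilon$. The weighted case then gives $\|\jt(\zeta,\partial_xu_-)\|_{X^{N-6}_\delta}\lesssim\epsilon$. A last application, with $j=2$, bounds $\jt^2u_-$.
\end{proof}

Since $N\ge12$, the Sobolev inequality in \eqref{eq:prod} gives
\begin{equation}\label{eq:point}
\begin{gathered}
|u_+|\lesssim\epsilon x^{-\delta}(1+x\tau)^{-2},\qquad|u_-|\lesssim\epsilon x^{-\delta}\jt^{-2},\\
|\zeta|+|\partial_xu_-|\lesssim\epsilon x^{-\delta}\jt^{-1},
\end{gathered}
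\end{equation}
with the same bounds for up to three derivatives $\dd$. For $x$ below $x_+/\jt$, integrate $\partial_xu_-$ from that value. This gives
\begin{equation}\label{eq:uminus}
|u_-|\lesssim\epsilon\jt^{-2+\delta}
\end{equation}
everywhere, again with three derivatives. These are the bounds for $\alpha_\pm$ in Theorem \ref{thm:main}. By \eqref{eq:null}, they imply the stated bound for $D\Psi$ on $r\le R$. They also imply, with up to two derivatives,
\begin{equation}\label{eq:dxPsi}
|D\Psi|\lesssim\epsilon x^{-\delta}\big((1+x\tau)^{-2}+\jt^{-1}\big),\qquad
\int_0^{x_+}|\partial_x\Psi|\,dx\lesssim\epsilon\jt^{-1+\delta}.
\end{equation}

\subsection{Identification of the limit}
\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:scri} and \eqref{eq:uminus}, the traces of $\sA$ and $\Psi$ on $\scri$ converge at the rate $\epsilon\jt^{-1+\delta}$. Call the limits $\sA_\infty\in C^3(\mathbb S^2)$ and $\Psi_\infty\in C^2(\mathbb S^2)$. By \eqref{eq:global}, $|\Psi_\infty|\lesssim\epsilon$. By \eqref{eq:dxPsi}, $\Psi(\tau,x,\cdot)$ converges to $\Psi_\infty$ in $C^1(\mathbb S^2)$ at the same rate, uniformly in $x$.

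For each $x>0$, $D\Psi\to0$ as $\tau\to\infty$. Also $|\sA-\sA|_{\scri}|\lesssim x^{1-\delta}$, uniformly in $\tau$. Letting $\tau\to\infty$ and then $x\to0$ shows that $\Psi_\infty$ is parallel for $\sA_\infty$.

On $\scri$, one has $F(\mb_0,\mm_0)=2i\Im\Psi+O(|\alpha_-|)$. So the curvature of $\sA_\infty$ is $\Im\Psi_\infty$ times the area form, and it is parallel. Choose a faithful unitary representation of $G$. In it, each eigenspace of $\Im\Psi_\infty$ is a parallel subbundle over $\mathbb S^2$. If its rank is $d$ and the eigenvalue is $it$, its Chern number is $\pm2dt$. This is an integer and is $O(\epsilon)$, so $t=0$. Hence $\Im\Psi_\infty=0$ and $\sA_\infty$ is flat.

Since $\mathbb S^2$ is simply connected, a $C^3$ gauge transformation depending only on the angles makes $\sA_\infty=0$. It preserves \eqref{eq:gauge}, and it turns $\Psi_\infty$ into a constant $q\in\mathfrak g$. Thus $|\Psi-q|\lesssim\epsilon\jt^{-1+\delta}$.

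The pull-back of $A_q$ to $\scri$ vanishes. A smooth, $\tau$-independent gauge transformation that commutes with $q$ brings $A_q$ to the form $A_q'=\int_0^xF_q(\partial_x,\cdot)\,dx$. In the gauge \eqref{eq:gauge},
\[
A-A_q'=\sA|_{\scri}+\int_0^x(F-F_q)(\partial_x,\cdot)\,dx .
\]
By \eqref{eq:point}, \eqref{eq:uminus} and the bound for $\Psi-q$, this is $O(\epsilon\jt^{-1+\delta})$. Undoing the last gauge transformation gives the estimate for $A-A_q$.

Finally, integrating the pointwise bounds over $\Sigma_\tau$ gives
\[
E[F-F_q](\tau)\lesssim\epsilon^2\jt^{-2+2\delta}.
\]
Since $E[F_q]\lesssim\epsilon^2$, the uniform energy bound follows.
\end{proof}

\end{document}
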